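\documentclass{amsart}
\usepackage{amssymb,mathtools,mathrsfs}

\newcommand{\bb}{\mathbb}
\newcommand{\mrm}{\mathrm}
\newcommand{\A}{\bb{A}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ran}{r_{\mrm{an}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
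\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Growth of the analytic rank over quintic fields]{Growth of the analytic rank of elliptic curves over quintic fields of every signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_{/\bb{Q}}$ be any elliptic curve. We show that $L(E/K,s)/L(E/\bb{Q},s)$ is entire for every quintic field $K$, and we compute the density of the quintic fields over which the analytic rank of $E$ grows by an odd number. This density always lies between $5/13$ and $8/13$. For a modular elliptic curve over a totally real field we obtain the analogous results for quintic extensions of totally positive discriminant. Fornea had found a positive proportion, within a single signature, for curves of odd conductor with a prime of multiplicative reduction. Our main tool is a converse theorem for $\mrm{GL}_2$ that uses only twists with finite image. Combined with the recent proofs of Artin's holomorphy conjecture, it shows that every irreducible two-dimensional Artin representation of a totally real field is automorphic.
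\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E$ be a modular elliptic curve over a totally real field $F$, and let $K/F$ be a finite extension. The Birch and Swinnerton-Dyer conjecture predicts that new points of infinite order over $K$ are detected by the analytic rank $\ran(E/K)=\mrm{ord}_{s=1}L(E/K,s)$. When the Galois closure of $K/F$ is not solvable, it is already hard to show that this integer is defined, and that it is at least $\ran(E/F)$. The first such extensions have degree five. Bhargava \cite{Bha10} and Bhargava, Shankar and Wang \cite{BSW} proved that the number of $S_5$-quintic extensions of $F$ whose relative discriminant has norm at most $X$ is asymptotic to $c_{5,F}X$, with $c_{5,F}>0$. We write $G_5(E_{/F};X)$ for the number of quintic extensions in this range with $\ran(E/K)>\ran(E/F)$.

Fornea \cite{For} proved that $G_5(E_{/F};X)\asymp X$ if $E$ has odd conductor and a prime of multiplicative reduction. He wrote $\rho_K=\mrm{Ind}_K^F\mathbf{1}-\mathbf{1}$ as the tensor induction of an icosahedral representation of the quadratic resolvent of $K$; see also Calegari \cite{Cal}. That representation is modular by \cite{PS} when it is totally odd, which confines the method to fields with $K\otimes_FF_v\cong\bb{R}\times\bb{C}^2$ at every real place $v$. For the Mordell--Weil rank, Lemke Oliver and Thorne \cite{LOT} constructed $\gg X^{1/5-\epsilon}$ quintic fields over which a given rational elliptic curve gains rank.

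Over $\bb{Q}$ we treat all curves and all quintic fields. The answer involves a rational number $\kappa(E)=\prod_v\kappa_v(E)\in[-1,1]$, a product over the bad primes of averages of local root numbers (Definition \ref{def:kappa}). At a multiplicative prime of norm $q$, with $a_v=1$ or $-1$ according as the reduction is split or not,
\begin{equation}\label{eq:mult}
\kappa_v(E)=\frac{1-2a_vq}{q^4+q^3+2q^2+2q+1}.
\end{equation}

\begin{main}\label{A}
Let $E_{/\bb{Q}}$ be an elliptic curve. For every quintic field $K$ the ratio $L(E/K,s)/L(E/\bb{Q},s)$ is entire. The quintic fields for which $\ran(E/K)-\ran(E/\bb{Q})$ is odd, and therefore positive, have density
\[
\delta(E)=\frac12-\frac{3}{26}\,\kappa(E)\in\Big[\frac5{13},\frac8{13}\Big].
\]
In particular $G_5(E_{/\bb{Q}};X)\ge\big(\delta(E)+o(1)\big)c_{5,\bb{Q}}X$.
\end{main}

\begin{main}\label{B}
Let $E$ be a modular elliptic curve over a totally real field $F$ of degree $d$. For every quintic extension $K/F$ of totally positive discriminant the ratio $L(E/K,s)/L(E/F,s)$ is entire. Among the $S_5$-quintic extensions of any given signature with totally positive discriminant, the analytic rank grows by an odd number with density $(1-\kappa(E))/2$. Hence
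\[
G_5(E_{/F};X)\ge\Big(\Big(\frac8{13}\Big)^{d}\,\frac{1-\kappa(E)}2+o(1)\Big)c_{5,F}X.
\]
One has $\kappa(E)<1$ unless, at every prime $v$, the curve acquires good reduction over an abelian extension of $F_v$. For instance, $G_5(E_{/F};X)\asymp X$ if $j(E)$ is not integral or if the conductor of $E$ is not a square.
\end{main}

The value $5/13$ is attained by a curve for which odd growth occurs only over fields with exactly one complex place (Example \ref{ex}). So the new signatures are needed even to get $G_5(E_{/\bb{Q}};X)\asymp X$ for all $E$ from root numbers. Growth by two or more is expected to have density zero (compare \cite[\S1]{LOT}), and in that case the lower bound in Theorem \ref{A} is an asymptotic equality. We do not prove the matching upper bound. For $F\neq\bb{Q}$ we also leave open the extensions whose discriminant is negative at some real place.

We use the following recent result. It was announced by Alp\"oge and a collaborator, and proofs have been given by Chen and by Liu; we refer to the preprint \cite{Liu} for the history.

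\begin{theorem}[{Artin holomorphy, \cite[Theorem 1.1]{Liu}}]\label{artin}
The Artin $L$-function of a non-trivial irreducible representation of the Galois group of a finite Galois extension of number fields is entire, and so is its completion.
\end{theorem}

For the signature considered by Fornea our results do not depend on Theorem \ref{artin}. In particular the last two sentences of Theorem \ref{B}, and its lower bound with $15/26$ in place of $8/13$, are independent of it (Remark \ref{indep}).

\subsubsection*{Strategy of the proof}
Following Fornea, we reduce to the automorphy of an icosahedral representation $\sigma$ of the quadratic resolvent $M$, which is now totally real or imaginary quadratic. Theorem \ref{artin} does not give this directly. The converse theorem of Jacquet and Langlands \cite{JL}, like its refinement by Booker and Krishnamurthy \cite{BK}, requires $L(s,\sigma\otimes\mu)$ to be entire for Hecke characters $\mu$ of infinite order. For $M\ne\bb{Q}$ these are in general not translates of Artin $L$-functions. Our main technical result closes this gap.

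\begin{main}\label{C}
Let $M$ be a totally real or an imaginary quadratic field. Every irreducible Artin representation $\sigma:G_M\to\mrm{GL}_2(\bb{C})$ is automorphic.
\end{main}

For $M$ totally real, the units leave few Hecke characters of finite order. We twist instead by the ring class characters of all CM extensions of $M$, organized as a family indexed by definite binary quadratic forms. This family is large enough that its first moment can be computed with an error smaller than any power of the conductor. We weight the forms by a wave packet of Eisenstein series attached to a \emph{zero} of $L(s,\mu^2)$. The main term then contains a translate of $L(s,\sigma\otimes\mu)$, and the functional equations of the members of the family rule out its poles. That an $L$-function can be continued by finding it in the mean value of a family is an idea from the theory of multiple Dirichlet series; see for example \cite{BFH}. For $M$ imaginary quadratic we give a shorter argument with additive twists, in the spirit of Booker \cite{Boo}.

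Throughout, an irreducible Artin representation $\sigma$ is called \emph{automorphic} if the product $\bigotimes_v\pi(\sigma_v)$ given by the local Langlands correspondence is cuspidal automorphic. We write $\tilde\sigma$ for the dual, $\Lambda$ for completed $L$-functions, and $L^S$ for Euler products over the places outside $S$. An entire Artin $L$-function has finite order by Brauer induction, so it grows at most polynomially in vertical strips. We put
\[
\ba(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad \bn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bw=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]

\section{On binary quadratic forms}\label{sec:forms}

Let $V$ be the space of forms $Q=[a,b,c]=ax_1^2+bx_1x_2+cx_2^2$. The group $G=\mrm{PGL}_2$ acts by $Q^g(x)=Q(gx)/\det g$ and preserves $D(Q)=b^2-4ac$. Set
\[
\theta=\begin{pmatrix}0&-c\\a&b\end{pmatrix},\qquad\delta_Q=2\theta-b.
\]
Then $\delta_Q^2=D(Q)$, $2Q(x)=\det(x,\delta_Qx)$ and $\delta_{Q^g}=g^{-1}\delta_Qg$. Over a field $k$, the quadratic algebra $R_Q=k[\delta_Q]$ acts on $k^2=ke_1\oplus ke_2$, and $Q(tx)=\mrm{N}(t)Q(x)$ for $t\in R_Q$. We write $\ell_x$ for the linear form $\det(x,\cdot)$.

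\subsubsection*{Local computation}
Let $k$ be a $p$-adic field with $p$ odd, ring of integers $\oo$, uniformizer $\varpi$ and residue field of order $q$. Let $\psi$ be an unramified additive character, and let $\sigma=|\cdot|^{u_1}\oplus|\cdot|^{u_2}$, with $u_1,u_2\in i\bb{R}$, be an unramified parameter. We normalize volumes in $k^2$ and in $R_Q$ by $\vol(\oo^2)=\vol(\oo+\oo\delta_Q)=1$. The next definition is modelled on the balanced triples of ideals in Bhargava's work on cubes \cite{Bha04}.

\begin{definition}
A pair of lattices $I\subset R_Q$, $J\subset k^2$ is \emph{balanced} if $IJ\subset\oo^2$ and $\vol(I)\vol(J)=1$. For $x\in k^2$ with $Q(x)\ne0$ we put
\[
\cA_\sigma(Q,x)=\sum_{\substack{(I,J)\text{ balanced}\\1\in I,\ x\in J}}\vol(I)^{-u_1}\Big(\frac{|Q(x)|}{\vol(J)}\Big)^{u_2}.
\]
\end{definition}

Clearly $\cA_\sigma(Q^g,g^{-1}x)=\cA_\sigma(Q,x)$ for $g\in\mrm{GL}_2(\oo)$, so it suffices to compute $\cA_\sigma$ at multiples of $e_1$.

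\begin{lemma}\label{formula}
The number $\cA_\sigma([a,b,c],me_1)$ vanishes unless $a,b,c,m\in\oo$, and then it equals
\[
\sum_{m=m_0m_1m_2}\ \sum_{a=r_1r_2}|m_0m_1^2r_1|^{u_1}|m_0m_2^2r_2|^{u_2}\,
\#\left\{(y_1,y_2)\in(\oo/m_0)^2:\begin{array}{l}b\equiv r_1y_1+r_2y_2\\c\equiv y_1y_2\end{array}\right\}.
\]
Here all factors lie in $\oo$, and $m_1,m_2,r_1$ are powers of $\varpi$. Moreover, if $D(Q)\neq0$, the balanced pairs form finitely many orbits under the action $(I,J)\mapsto(t^{-1}I,tJ)$ of $R_Q^\times$.
\end{lemma}

\begin{proof}
Given a pair in the sum, write $I\cap k=m_1^{-1}\oo$ and $J\cap ke_1=m_2^{-1}m\oo e_1$, and put $m_0=m/m_1m_2$. The balanced pair $(I',J')=(m_1I,m_1^{-1}J)$ has $I'\cap k=\oo$ and $J'\cap ke_1=m_0\oo e_1$. The pairs of lattices with these intersections and with $\vol(I')\vol(J')=1$ are
\[
I'=\langle1,\xi\rangle,\quad\xi=\frac{\theta-r_1y_1}{m_0r_1},\qquad J'=\langle m_0e_1,\ r_1e_2-y_2e_1\rangle,
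\]
for unique $r_1\in\varpi^{\bb{Z}}$ and $y_1,y_2\in k/m_0\oo$. With $r_2=a/r_1$, the four products of basis elements are
\[
m_0e_1,\quad r_1e_2-y_2e_1,\quad r_2e_2-y_1e_1,\quad\frac{(y_1y_2-c)e_1+(b-r_1y_1-r_2y_2)e_2}{m_0}.
\]
They lie in $\oo^2$ exactly when $m_0,r_1,r_2,y_1,y_2\in\oo$ and the two congruences hold. The formula follows, because $\vol(J)=\vol(I)^{-1}=|m_0m_1^2r_1|$.

Suppose $D(Q)\ne0$. After a change of basis of $\oo^2$, any given orbit contains a pair $(I',J')$ as above. The identities
\[
\theta=m_0r_1\xi+r_1y_1,\qquad\theta\xi=(b-r_1y_1)\xi+\frac{y_1(b-r_1y_1)-r_2c}{m_0}
\]
show that $I'$ is a module over the order $\oo[\delta_Q]$. There are finitely many such lattices up to $R_Q^\times$. For each of them, $J'$ is a sublattice of given volume of the lattice $\{x:I'x\subset\oo^2\}$.
\end{proof}

Define $c_\sigma$ on $k^\times/\oo^\times$ by $\sum_{j\in\bb{Z}}c_\sigma(\varpi^j)q^{-js}=L(s,\sigma)$, and define $c_{\Sym^2\sigma}$ in the same way.

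\begin{corollary}\label{props}
The function $\cA_\sigma$ has the following properties.
\begin{enumerate}
\item[(i)] It is supported on integral $Q$ and $x$, and $|\cA_\sigma(Q,x)|\le|Q(x)|^{-2}$. It equals $1$ if $Q$ and $x$ are integral and $Q(x)$ is a unit.
\item[(ii)] $\cA_\sigma(Q+\ell_x\ell,x)=\cA_\sigma(Q,x)$ for every integral linear form $\ell$.
\item[(iii)] $\int_{k^2}\cA_\sigma([a,b,c],me_1)\,db\,dc=c_\sigma(a)\,c_{\Sym^2\sigma}(m)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In Lemma \ref{formula} there are at most $|m|^{-1}|a|^{-1}$ factorizations. The cardinality is at most $|m|^{-2}$, depends only on $b$ and $c$ modulo $m$, and has mean value $1$ as $(b,c)$ runs over $\oo^2$.
\end{proof}

The purpose of $\cA_\sigma$ is that it satisfies an exact functional equation even when $Q$ is imprimitive or $\oo[\delta_Q]$ is not maximal. Suppose $D(Q)\neq0$ and $Q(x_0)\ne0$. Put $R=R_Q$ and $\psi_Q(t)=\psi(\tr(t/\delta_Q))$, and give the maximal compact subgroup of $R^\times$ volume $1$. For a unitary character $\chi$ of $R^\times/k^\times$ and $\re s>0$, set
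\[
\cZ(s,\sigma,\chi)=\int_{R^\times}\cA_\sigma(Q,tx_0)\,|Q(tx_0)|^s\chi(t)\,d^\times t.
\]
We write $\sigma_R$ for the restriction of $\sigma$ to $R$.

\begin{proposition}\label{localFE}
The quotient $\cZ(s,\sigma,\chi)/L(s,\sigma_R\otimes\chi)$ is a polynomial in $q^{\pm s}$. It equals $1$ if $Q$ and $x_0$ are integral, $D(Q)$ and $Q(x_0)$ are units, and $\chi$ is unramified. Furthermore,
\[
\cZ(1-s,\tilde\sigma,\chi)=\gamma(s,\sigma_R\otimes\chi,\psi_Q)\,\cZ(s,\sigma,\chi).
\]
\end{proposition}

\begin{proof}
For a lattice $I\subset R$ consider the Tate integral
\[
z_I(s)=\int_{I\cap R^\times}\chi(t)\Big(\frac{|\mrm{N}t|}{\vol(I)}\Big)^sd^\times t.
\]
Let $(I_j,J_jx_0)$, with $J_j\subset R$, represent the orbits of balanced pairs, and let $U_j\subset R^\times$ be their stabilizers. We have $\vol(J_jx_0)=|Q(x_0)|\vol(J_j)$. Adding $s$ to both $u_1$ and $u_2$ multiplies $\cA_\sigma(Q,x)$ by $|Q(x)|^s$. The sum over one orbit is a convolution on $R^\times$, and so
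\[
\cZ(s,\sigma,\chi)=\sum_j\vol(U_j)^{-1}z_{I_j}(s+u_1)\,z_{J_j}(s+u_2).
\]
This proves the first assertion. It also proves the second, since in that case there is one orbit and we may take both lattices to be the maximal order.

It remains to show that $z_I(1-s)=\gamma(s,\chi,\psi_Q)z_I(s)$. The form $\tr(t\bar t'/\delta_Q)$ is alternating, and is unimodular on $\oo+\oo\delta_Q$. Hence our volume is self-dual for $\psi_Q$, and the Fourier transform of $1_I$ is $|\nu|1_{\nu^{-1}\bar I}$, where $\nu\in k^\times$ has $|\nu|=\vol(I)$. Since $\chi(\nu)=1$ and $\chi^{-1}(\bar t)=\chi(t)$, Tate's functional equation reads
\[
|\nu|^sz_I(1-s)=\gamma(s,\chi,\psi_Q)\,|\nu|^sz_I(s).\qedhere
\]
\end{proof}

\subsubsection*{Global functional equation}
Until the end of Section \ref{sec:moment}, $M$ is a totally real field of degree $n$ with ad\`ele ring $\A$ and standard additive character $\psi$. We fix an irreducible, non-dihedral Artin representation $\sigma:G_M\to\mrm{GL}_2(\bb{C})$. Let $S$ be a finite set of places containing those above $2\infty$ and those where $\psi$ or $\sigma$ ramifies. Subscripts and superscripts $S$ denote components in $S$ and outside $S$.

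For $v\in S$ let $R_v$ be $\bb{C}$ if $v$ is real, and the unramified quadratic extension of $M_v$ otherwise. Let $Q_0\in V(M_S)$ be given by the norm forms of the $R_v$. Fix a compact neighbourhood $\cU$ of $Q_0$ on which, for every $v\in S$, the square class of $D(Q)_v$ and the value $\det\sigma_v(D(Q)_v)$ are constant. We view a real number $H>0$ as the id\`ele equal to $H$ at the real places and to $1$ elsewhere.

For $Q\in V(\A)$ and $x\in(\A^S)^2$ such that $Q^S(x)$ is invertible, put
\[
\cA_\sigma(Q,x)=\prod_{v\notin S}\cA_{\sigma_v}(Q_v,x_v),\qquad\bN(Q,x)=\prod_{v\notin S}|Q_v(x_v)|_v^{-1}.
\]
For $Q\in V(M)$ and $g\in G(\A)$ with $Q^g_S\in H\cU$, and for $\re s$ large, define
\[
\Xi_\sigma(s,Q,g)=|D(Q)|_S^s\sum_{x,z}\cA_\sigma(Q^g,zg^{-1}x)\,\bN(Q^g,zg^{-1}x)^{-s}.
\]
Here and below, $x$ runs over representatives of $\bb{P}^1(M)$ in $M^2$, and $z$ runs over $(\A^S)^\times/\prod_{v\notin S}\oo_v^\times$. The sum does not depend on the representatives or on the lift of $g$ to $\mrm{GL}_2(\A)$.

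\begin{proposition}\label{globalFE}
The function $\Xi_\sigma(s,Q,g)$ is entire, has polynomial growth in vertical strips, and satisfies $\Xi_\sigma(s,Q,g)=\gamma(s)\,\Xi_{\tilde\sigma}(1-s,Q,g)$. The factor
\[
\gamma(s)=\prod_{v\in S}\det\sigma_v(-D(Q_0))^{-1}\,\gamma(s,\sigma_{R_v},\psi_v\circ\tr)
\]
is independent of $Q$, $g$ and $H$.
\end{proposition}

\begin{proof}
The algebra $R=R_Q$ is a CM field with completion $R_v$ at each $v\in S$. As the groups $R_v^\times/M_v^\times$ are compact, $R^\times/M^\times$ is discrete and cocompact in $(\A_R^S)^\times/(\A^S)^\times$. The characters of the quotient are Hecke characters $\chi$ of $R$ \emph{of finite order}, trivial on $\A^\times$ and on $R_v^\times$ for $v\in S$. The group $R^\times/M^\times$ acts simply transitively on $\bb{P}^1(M)$, so Poisson summation gives
\[
|D(Q)|_S^{-s}\,\Xi_\sigma(s,Q,g)=C_R\sum_\chi\prod_{v\notin S}\cZ(s,\sigma_v,\chi_v).
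\]
The local integrals are formed with $Q^{g_v}$ and $x_0=g_v^{-1}e_1$. The sum is finite, because the integrand is invariant under a compact open subgroup. The constant $C_R$ is the same for $\sigma$ and $\tilde\sigma$.

By Proposition \ref{localFE}, each product is $L^S(s,\sigma_R\otimes\chi)$ times a finite Dirichlet series. Since $\sigma_R$ is irreducible, Theorem \ref{artin} shows that it is entire and of polynomial growth. Now $\psi_Q$ is a character of $\A_R/R$, and $\chi^{-1}$ is the Galois conjugate of $\chi$. Therefore Proposition \ref{localFE} and the functional equation of $L(s,\sigma_R\otimes\chi)$ give
\[
\prod_{v\notin S}\cZ(s,\sigma_v,\chi_v)=\prod_{v\in S}\gamma(s,\sigma_{R_v},\psi_{Q,v})\prod_{v\notin S}\cZ(1-s,\tilde\sigma_v,\chi_v).
\]
Finally $\mrm{N}\delta_Q=-D(Q)$, so that
\[
\gamma(s,\sigma_{R_v},\psi_{Q,v})=\det\sigma_v(-D(Q))^{-1}|D(Q)|_v^{1-2s}\,\gamma(s,\sigma_{R_v},\psi_v\circ\tr).\qedhere
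\]
\end{proof}

\section{A weighted first moment}\label{sec:moment}

Let $\mu$ be a unitary Hecke character of $M$, unramified outside $S$, such that $\mu^2$ is not a power of the norm. Then $\Lambda(s,\mu^2)$ is entire and has infinitely many zeros, all in the strip $0<\re s<1$. We fix one of them, $\beta$, and put
\[
\lambda=\mu\,|\cdot|^{(1+\beta)/2}.
\]
Let $\bb{K}$ be the standard maximal compact subgroup of $G(\A)$ and $N$ the upper unipotent subgroup. By reduction theory, $G(M)\backslash G(\A)$ has finite volume and is covered by the elements
\begin{equation}\label{eq:siegel}
g=\ba(\tau)g_0,\qquad\tau\ge1\text{ real},\quad g_0\text{ in a fixed compact subset of }\mrm{GL}_2(\A).
\end{equation}

\subsubsection*{The weight attached to a zero}
The next lemma uses the link between zeros of $L$-functions and averages over long horocycles, which goes back to Zagier \cite{Zag}. For $k\in\bb{K}_S$ put $f(k)=\lambda_S\big(Q_0^{k^{-1}}(e_1)\big)^{-1}$.

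\begin{lemma}\label{weight}
There is a continuous function $\Omega$ on $G(M)\backslash G(\A)/\bb{K}^S$ with the following properties for every $A\ge1$. In the notation \eqref{eq:siegel} one has $\Omega(g)\ll_A\tau^{-A}$, and the constant term satisfies
\[
\Omega_N(\ba(y)k)=\lambda(y)f(k)+O_A(|y|^A)\qquad(y\in\A^\times,\ k\in\bb{K}_S).
\]
\end{lemma}

\begin{proof}
Choose $h\in C_c^\infty(\bb{R}_{>0})$ with $h\ge0$ and $h(1)>0$. Let $\Phi=\bigotimes\Phi_v$, where $\Phi_v=1_{\oo_v^2}$ for $v\notin S$ and $\Phi_v(x)=\lambda_v(Q_0(x))^{-1}h(|Q_0(x)|_v)$ for $v\in S$. With $\lambda_u=\lambda|\cdot|^u$, consider the Eisenstein series
\[
\mathscr{E}_u(g)=\lambda_u(\det g)^{-1}\int_{M^\times\backslash\A^\times}\sum_{x\in M^2\setminus0}\Phi(tg^{-1}x)\,\lambda_u^2(t)\,d^\times t.
\]
Its constant term is $f_u+f'_u$, where
\begin{align*}
f_u(g)&=\lambda_u(\det g)^{-1}\int_{\A^\times}\Phi(tg^{-1}e_1)\,\lambda_u^2(t)\,d^\times t,\\
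f_u'(g)&=\lambda_u(\det g)^{-1}\int_{\A^\times}\int_\A\Phi\big(g^{-1}(\xi e_1+te_2)\big)\,d\xi\ \lambda_u^2(t)|t|^{-1}d^\times t.
\end{align*}
By our assumption on $\mu$, these Tate integrals are entire in $u$ and bounded in vertical strips, uniformly for $g\in\bb{K}$. Under $g\mapsto\ba(y)g$ they are multiplied by $\lambda_u(y)$ and by $\lambda_u^{-1}(y)|y|$ respectively. Poisson summation in $x_1$ shows that $\mathscr{E}_u-f_u-f_u'$ is entire and is $O_A(\tau^{-A})$, uniformly in vertical strips.

The function $f'_u(g)$ is an entire multiple of $\Lambda(\beta+2u,\mu^2)$, so $f_0'=0$. The integral $f_0$ converges absolutely. On $\bb{K}_S$ it is a positive multiple of $L^S(1+\beta,\mu^2)f$, because $|Q_0(x)|_v\in|M_v^\times|^2$ for $x\neq0$. We rescale $\Phi$ so that $f_0=f$ on $\bb{K}_S$, and define
\[
\Omega(g)=-\frac1{2\pi i}\int_{\re u=-1}\mathscr{E}_u(g)\,e^{u^2}\frac{du}u.
\]
In the contribution of $f'_u$ to $\Omega_N(\ba(y)k)$ there is no pole, so this contribution is $O(|y|^A)$ for every real $A$. The contribution of $f_u$ is $O(|y|^{-A})$, by moving the contour to the left. It is also $\lambda(y)f(k)+O(|y|^A)$, by moving the contour to the right across $u=0$. Both claims follow.
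\end{proof}

\subsubsection*{Evaluation of the moment}
Let $\mathscr{H}$ be the space of entire functions that decay faster than any power of $|s|$ in each vertical strip. For $\varphi\in\mathscr{H}$ put $\check\varphi(t)=\frac1{2\pi i}\int\varphi(s)t^{-s}ds$, the integral being over any vertical line. All the functions $(t\,d/dt)^j\check\varphi$ decay rapidly at $0$ and at $\infty$. Fix $w\in C_c^\infty(V(M_S))$ supported in $\cU$. For $H\ge1$ define
\[
I_\sigma(\varphi,H)=\int_{G(M)\backslash G(\A)}\Omega(g)\sum_{Q\in V(M)}w(Q_S^g/H)\ \frac1{2\pi i}\int\varphi(s)\,\Xi_\sigma(s,Q,g)\,ds\ dg.
\]
For each $g$ only finitely many $Q$ contribute, by Corollary \ref{props}(i). The main term will involve
\begin{gather*}
\cW(s)=\int_{\bb{K}_S}\int_{M_S^\times\times M_S^2}f(k)\lambda_S(y)\,w([y,b,c]^k)\,|b^2-4yc|_S^s\ d^\times y\,db\,dc\,dk,\\
J_\sigma(\varphi,T)=\frac1{2\pi i}\int_{\re s=2}\varphi(s)\,\cW(s)\,L^S(2s,\Sym^2\sigma)\,L^S(s,\sigma\otimes\lambda)\,T^s\,ds.
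\end{gather*}
The function $\cW$ is entire and bounded in vertical strips.

\begin{proposition}\label{moment}
For a suitable Haar measure on $G(\A)$, and for all $\varphi\in\mathscr{H}$ and $A>0$,
\[
I_\sigma(\varphi,H)=\lambda(H)H^{2n}J_\sigma(\varphi,H^{2n})+O_{A}(H^{-A}).
\]
\end{proposition}

\begin{proof}
Implied constants may depend on all the fixed data, and $C$ denotes exponents depending only on $n$. Put
\[
\cF(Q,x)=w(Q_S/H)\,\cA_\sigma(Q,x)\,\check\varphi\big(\bN(Q,x)/|D(Q)|_S\big),
\]
understood to be zero when $Q_S\notin H\cU$. Let $V_x$ be the plane of forms vanishing at $x$. For $g$ as in \eqref{eq:siegel} and a pair $(x,z)$, consider the function
\[
\Sigma_{g,x,z}(Q')=\sum_{Q\in V(M)}\cF\big((Q+Q')^g,zg^{-1}x\big)
\]
on the compact group $V_x(M)\backslash V_x(\A)$. Only forms with $Q(x)\ne0$ contribute, and
\begin{equation}\label{eq:opened}
I_\sigma(\varphi,H)=\int_{G(M)\backslash G(\A)}\Omega(g)\sum_{x,z}\Sigma_{g,x,z}(0)\,dg.
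\end{equation}
In the first two steps we show that $\Sigma_{g,x,z}(0)$ may be replaced here by the mean value of $\Sigma_{g,x,z}$, with a total error $O(H^{-A})$.

\emph{Step 1: truncation.}
Let $\mathfrak{m}$ be the fractional ideal prime to $S$ generated by the coordinates of $zg^{-1}x$. For fixed $g$ and $x$ it determines $z$, and only integral $\mathfrak m$ contribute. Let $\mrm{ht}(x)=\prod_v\|x\|_v$ be the height of $x$, formed with the maximum norms, and put $Y=\mrm{N}\mathfrak{m}\cdot\mrm{ht}(x)$. There are $O(Y_0^C)$ pairs $(x,z)$ with $\mathfrak m$ integral and $Y\le Y_0$.

The forms in $\cU$ are uniformly anisotropic, and $(Q+Q')^g(g^{-1}x)=Q(x)/\det g$. So the product formula shows that, for a non-zero term,
\[
\bN\asymp H^n\,|\det g|\,(\mrm{N}\mathfrak{m})^2\prod_v\|g^{-1}x\|_v^2,\qquad|D|_S\asymp H^{2n}.
\]
Thus the argument of $\check\varphi$ is $Y^2/H^n$, up to a factor $O(\tau^C)$ in either direction. The sum $\Sigma_{g,x,z}(Q')$ has $O((H\tau)^C)$ non-zero terms, since the differences of the forms $Q$ that occur lie in a fixed lattice and have size $O(H\tau^C)$. By Corollary \ref{props}(i),
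\[
\sup|\Sigma_{g,x,z}|\ll_A(H\tau Y)^C\min\big(1,(\tau^CH^n/Y^2)^A\big).
\]
The sum of these bounds over $(x,z)$ is $O((H\tau)^C)$. This proves that \eqref{eq:opened} converges absolutely. By the decay of $\Omega$, for any fixed $\epsilon>0$ the range $\tau>H^\epsilon$ contributes $O(H^{-A})$. If $\epsilon$ is small, so does the range $\tau\le H^\epsilon$, $Y>H^{2n/3}$. The same estimates hold for the mean values.

\emph{Step 2: Poisson summation.}
Suppose $\tau\le H^\epsilon$ and $Y\le H^{2n/3}$. By the finiteness of the class number and the unit theorem, we may choose $x\in\mathcal{O}_M^2$ so that its coordinates generate an ideal of bounded norm and $\|x\|_v\asymp\mrm{ht}(x)^{1/n}$ at each real place. We parametrize $V_x$ by linear forms $\ell$, through $\ell\mapsto\ell_x\ell$. For $Q\in V(M)$ put
\[
F_Q(\ell)=\cF\big((Q+\ell_x\ell)^g,zg^{-1}x\big),\qquad\ell\in\A^2.
\]
The class of $Q$ modulo $V_x(M)$ is determined by $Q(x)$. Hence $F_Q$ is non-zero for only $O(H^C)$ classes. Its support has volume $O(H^C)$, and $\bN$ does not depend on $\ell$.

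We have $(\ell_x\ell)^g=\ell_{g^{-1}x}\cdot(\ell\circ g)$. By Corollary \ref{props}(ii) and the local constancy of $w$ at the finite places, $F_Q$ is invariant under $(\mathfrak{c}\mathfrak{m}\widehat{\mathcal{O}}_M)^2$ for a fixed ideal $\mathfrak{c}$. Its rational frequencies therefore lie in a lattice whose non-zero vectors have length $\gg(\mrm{N}\mathfrak{m})^{-1/n}$. At the real places, the factors $w$ and $\check\varphi$ are functions of $(Q+\ell_x\ell)^g/H$ with bounded derivatives. So the derivatives of $F_Q$ of order $j$ are
\[
\ll_jH^C\big(\tau^C\,\mrm{ht}(x)^{1/n}/H\big)^j.
\]
Apply Poisson summation to $\sum_{\ell\in M^2}F_Q(\ell)$ and integrate by parts $j>2n$ times. The non-zero frequencies contribute
\[
\ll_jH^C\big(\tau^CY^{1/n}/H\big)^j\le H^{C+j(C\epsilon-1/3)}.
\]
For small $\epsilon$ and large $j$ this is $O(H^{-A})$, even after summing over $Q$, $x$ and $z$. The zero frequencies add up to the mean value of $\Sigma_{g,x,z}$.

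\emph{Step 3: unfolding.}
The group $G(M)$ acts transitively on the pairs consisting of a point $x\in\bb{P}^1(M)$ and a non-zero class in $V(M)/V_x(M)$. The stabilizer of $(e_1,[1,0,0])$ is $N(M)$. Hence, up to $O(H^{-A})$, the moment equals
\[
\int_{N(\A)\backslash G(\A)}\Omega_N(g)\sum_z\int_{\A^2}\cF([1,b,c]^g,zg^{-1}e_1)\,db\,dc\,dg.
\]
Write $g=\ba(y)k$ and $dg=|y|^{-1}d^\times y\,dk$. Since $[1,b,c]^{\ba(y)}=[y,b,c/y]$, the substitution $c\mapsto cy$ cancels the factor $|y|^{-1}$. Corollary \ref{props}(iii) evaluates the integrals over $b$ and $c$ outside $S$. The result is
\begin{multline}\label{eq:unfolded}
\int_{\bb{K}_S}\int_{\A^\times}\Omega_N(\ba(y)k)\,c_\sigma(\mathfrak{y})\\
\times\int_{M_S^2}w([y_S,b,c]^k/H)\,\Psi\Big(\frac{|b^2-4y_Sc|_S}{\mrm{N}\mathfrak{y}}\Big)db\,dc\,d^\times y\,dk.
\end{multline}
Here $\mathfrak{y}$ is the ideal of $y^S$, the numbers $c_\sigma(\mathfrak y)$ are the coefficients of $L^S(s,\sigma)$, and
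\[
\Psi(T)=\sum_{\mathfrak{m}}c_{\Sym^2\sigma}(\mathfrak{m})\,\check\varphi\Big(\frac{(\mrm{N}\mathfrak{m})^2}T\Big)=\frac1{2\pi i}\int\varphi(s)L^S(2s,\Sym^2\sigma)\,T^sds.
\]
As $\Sym^2\sigma$ is irreducible, Theorem \ref{artin} gives $\Psi(T)\ll_BT^{-B}$ for every real $B$.

Insert the formula of Lemma \ref{weight} into \eqref{eq:unfolded}, with exponent $B+2$. On the support we have $|y|\asymp H^n/\mrm{N}\mathfrak{y}$, so the error term contributes
\[
\ll H^{2n}\sum_{\mathfrak{y}}|c_\sigma(\mathfrak{y})|\Big(\frac{H^n}{\mrm{N}\mathfrak{y}}\Big)^{B+2}\Big(\frac{H^{2n}}{\mrm{N}\mathfrak{y}}\Big)^{-B}\ll H^{n(4-B)}.
\]
In the main term we use the integral for $\Psi$ on $\re s=2$. The sum over $\mathfrak{y}$ gives $L^S(s,\sigma\otimes\lambda)$. After scaling $(y_S,b,c)$ by $H$, the remaining integrals give $\lambda(H)H^{2n}H^{2ns}\cW(s)$.
\end{proof}

\begin{corollary}\label{entire}
Let $\varphi(s)=e^{s^2}\prod_{v\in S}L(1-s,\tilde\sigma_{R_v})^{-1}$. Then
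\[
(4^s-2)\,\varphi(s)\,\cW(s)\,L^S(2s,\Sym^2\sigma)\,L^S(s,\sigma\otimes\lambda)
\]
is entire.
\end{corollary}

\begin{proof}
Both $\varphi$ and $\varphi^*(s)=\varphi(1-s)\gamma(1-s)$ belong to $\mathscr{H}$. By Proposition \ref{globalFE}, for every $Y>0$,
\[
I_\sigma(Y^s\varphi,H)=I_{\tilde\sigma}(Y^{1-s}\varphi^*,H).
\]
Apply Proposition \ref{moment} to both sides. For fixed $Y$ and $T\to\infty$ we get
\[
J_\sigma(\varphi,YT)=Y\,J_{\tilde\sigma}(\varphi^*,T/Y)+O(T^{-A}).
\]
Comparing $Y=1$ at $T$ with $Y=2$ at $2T$ yields $J_\sigma(\varphi,4T)-2J_\sigma(\varphi,T)=O(T^{-A})$. This difference also decays rapidly as $T\to0$, as one sees by moving the contour in $J_\sigma$ to the right. Its integral against $T^{-s}d^\times T$ is therefore entire. For $\re s\ge2$, Mellin inversion identifies that integral with the function in the statement.
\end{proof}

\section{On Artin representations}

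We now prove Theorem \ref{C}. Dihedral representations are automorphic by \cite[\S12]{JL}, so let $\sigma$ be irreducible and not dihedral. Let $\mu$ be a unitary Hecke character of $M$. By Brauer induction and Hecke's theory, $\Lambda(s,\sigma\otimes\mu)$ is a ratio of entire functions of finite order, satisfies the usual functional equation, and has no poles outside $0<\re s<1$. If it has no poles at all, it is bounded in vertical strips. So by the converse theorem \cite[Theorem 12.2]{JL} it is enough to prove that
\begin{equation}\label{eq:goal}
L(s,\sigma\otimes\mu)\text{ is holomorphic in }0<\re s<1\text{, for all such }\sigma\text{ and }\mu.
\end{equation}

\begin{proposition}\label{real}
Statement \eqref{eq:goal} holds if $M$ is totally real.
\end{proposition}

\begin{proof}
If $\mu^2$ is a power of the norm, this is Theorem \ref{artin}. Otherwise suppose that $s_0$ is a pole. Replacing $(\sigma,\mu)$ by its dual if necessary, we may assume $0<\re s_0\le1/2$. Choose $S$ so that $\mu$ is unramified outside it, and choose the zero $\beta$ with $\im\beta\ne2\im s_0$. Then $L^S(s,\sigma\otimes\lambda)$ has a pole at
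\[
s_1=s_0-(1+\beta)/2,\qquad\text{where}\quad\re s_1<0,\quad\im s_1\ne0.
\]
We show that the other factors in Corollary \ref{entire} are non-zero at $s_1$ for a suitable $w$, which is a contradiction.

This is clear for $4^s-2$ and for $\varphi$. By the functional equation, the zeros of $L^S(s,\Sym^2\sigma)$ in $\re s<0$ are real. Finally, up to a positive constant,
\[
\cW(s_1)=\int_{V(M_S)}w(Q)\,|D(Q)|_S^{s_1}\int_{\bb{K}_S}\lambda_S\bigg(\frac{Q^{k^{-1}}(e_1)}{Q_0^{k^{-1}}(e_1)}\bigg)\frac{dk}{|Q^{k^{-1}}(e_1)|_S}\ dQ.
\]
The inner integral is continuous on $\cU$ and positive at $Q_0$. Hence $\cW(s_1)\ne0$ if $w\ge0$ is non-zero and supported close enough to $Q_0$.
\end{proof}

\begin{proposition}\label{imag}
Statement \eqref{eq:goal} holds if $M$ is imaginary quadratic.
\end{proposition}

\begin{proof}
In this proof $|\cdot|$ is the usual absolute value when applied to complex numbers, and $\psi_\infty(z)=e^{2\pi i(z+\bar z)}$. Let $\pi=\bigotimes_v\pi(\sigma_v)$. The representation $\pi_\infty$ has a spherical Whittaker function with $W_\infty(\ba(y))=|y|K_0(4\pi|y|)$. For $W$ in the Whittaker model of the finite part of $\pi$, put
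\[
U(g)=\sum_{\xi\in M^\times}(W_\infty\otimes W)(\ba(\xi)g).
\]
This function is left invariant under the upper triangular matrices of $\mrm{GL}_2(M)$. Its value at the archimedean element $\bn(z)\ba(y)$, for $z\in\bb{C}$ and $y>0$, is
\[
u(z,y)=\sum_{\xi\in M^\times}W(\ba(\xi))\,|\xi|y\,K_0(4\pi|\xi|y)\,\psi_\infty(\xi z).
\]
The coefficients $W(\ba(\xi))$ are supported on a lattice and grow at most polynomially.

\emph{Step 1: what the twists of finite order give.}
We claim that $U(\bw g)=U(g)$ whenever $g_\infty=\ba(y)$. The functions $t\mapsto U(\ba(t)g)$ and $t\mapsto U(\bw\ba(t)g)$ on the id\`ele class group are invariant under the unit circle of $\bb{C}^\times$ and under a compact open subgroup of the finite id\`eles. So they factor through the product of $\bb{R}_{>0}$ and a finite group, and their Mellin transforms involve only twists of $\sigma$ by characters of finite order. These twists are entire by Theorem \ref{artin}. As in the proof of \cite[Theorem 11.3]{JL}, the local and global functional equations show that the two Mellin transforms continue to the same entire function, bounded in vertical strips. The claim follows by Mellin inversion.

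Choose a non-zero ideal $\mathfrak{q}$ such that $\gamma_q=\left(\begin{smallmatrix}1&0\\-q&1\end{smallmatrix}\right)$ fixes $W$ for all $q\in\mathfrak{q}$. For $q\ne0$, the matrix $\gamma_q$ is an upper triangular matrix times $\bw\,\bn(-1/q)$. The claim therefore gives $U(\gamma_qg)=U(g)$ for the archimedean element $g=\bn(1/q)\ba(y)$. In other words,
\begin{equation}\label{eq:additive}
u(1/q,y)=u\big(-1/q,\ 1/(|q|^2y)\big)\qquad(q\in\mathfrak{q}\setminus0,\ y>0).
\end{equation}

\emph{Step 2: interpolation in $q$.}
Fix $r>0$ and put $\Delta(z)=u(z,|z|/r)-u(-z,r|z|)$ for $z\in\bb{C}^\times$. This decays rapidly as $z\to\infty$. The smooth function $P(q)=\Delta(1/q)$ vanishes on $\mathfrak{q}\setminus0$ by \eqref{eq:additive}. Termwise differentiation shows that its derivatives of order $j$ are $O_j(|q|^{C-j})$ for $|q|\ge1$, with $C$ independent of $j$.

Given a large $q\in\bb{C}$, take a $j\times j$ array of points of $\mathfrak{q}$ at distance $O_j(1)$ from $q$. The Taylor polynomial of $P$ at $q$ of degree $j-1$ is $O(|q|^{C-j})$ on this array. By Lagrange interpolation the same bound holds for its value $P(q)$ at $q$. Hence $\Delta$ also decays rapidly as $z\to0$.

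\emph{Step 3: the Mellin transform.}
For $k\in\bb{Z}$, the integral of $\Delta(z)(z/|z|)^k|z|^{2s-1}$ over $\bb{C}^\times$ is therefore entire. For $\re s$ large it is a non-zero constant times
\[
(4\pi)^{-2s}\,\mathscr{D}(s)\,\big(g_s(r)-(-1)^kg_s(1/r)\big),\qquad\mathscr{D}(s)=\sum_\xi W(\ba(\xi))\Big(\frac{\xi}{|\xi|}\Big)^{-k}|\xi|^{1-2s}.
\]
Here, with $\alpha=s+|k|/2$ and $\re s>0$,
\begin{align*}
g_s(r)&=r^{2s-1}\int_0^\infty K_0(x)J_{|k|}(rx)\,x^{2s-1}dx\\
&=\frac{2^{2s-2}\,\Gamma(\alpha)^2}{|k|!}\,r^{2\alpha-1}\,{}_2F_1(\alpha,\alpha;|k|+1;-r^2).
\end{align*}
Fix $s$ with $0<\re s<1$, so that $\alpha$ and $|k|+1-\alpha$ have positive real part. Recall that
\[
{}_2F_1(\alpha,\alpha;c;-x)\sim\frac{\Gamma(c)}{\Gamma(\alpha)\Gamma(c-\alpha)}\,x^{-\alpha}\log x\qquad(x\to+\infty).
\]
As $r\to0$ we get $g_s(r)\sim c_1r^{2\alpha-1}$ and $g_s(1/r)\sim c_2\,r\log r$, with $c_1c_2\ne0$. So $g_s(r)\ne(-1)^kg_s(1/r)$ for some $r$. Thus $\mathscr{D}$ continues meromorphically to $\re s>0$ and has no pole in $0<\re s<1$, for every $W$ and $k$.

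After an imaginary shift of $s$ we may assume $\mu_\infty(z)=(z/|z|)^k$. For a suitable $W$, the function $L(s,\sigma\otimes\mu)$ is the integral of $W(\ba(t))\mu(t)|t|_\A^{s-1/2}$ over the finite id\`eles. The integrand is invariant under a compact open subgroup $\mathscr{K}$, and $M^\times\mathscr{K}$ has finite index. So $L(s,\sigma\otimes\mu)$ is a finite sum of exponentials in $s$ times series $\mathscr{D}(s)$ attached to translates of $W$.
\end{proof}

This completes the proof of Theorem \ref{C}. We apply it to the representation $\rho_K$.

\begin{corollary}\label{quintic}
Let $K/F$ be a quintic extension such that $M=F\big(\sqrt{\mrm{disc}(K/F)}\big)$ is totally real or imaginary quadratic. Then every irreducible constituent of $\rho_K$ is automorphic.
\end{corollary}

\begin{proof}
If the Galois group is solvable, it is contained in $\bb{F}_5\rtimes\bb{F}_5^\times$. The constituents of $\rho_K$ are then induced from characters of a cyclic extension of $F$, and cyclic automorphic induction applies \cite{AC,Hen}.

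Otherwise the Galois closure of $K/F$ has group $A_5$ over $M$. The two-dimensional irreducible representations of $\mrm{SL}_2(\bb{F}_5)$ are exchanged by the outer automorphism, and their tensor product is the four-dimensional irreducible representation of $A_5$. By Tate's theorem \cite[Theorem 4]{Ser}, the two resulting projective representations of $G_M$ lift to Artin representations $\sigma$ and $\sigma'$. These are automorphic by Theorem \ref{C}, and $\sigma\otimes\sigma'\cong\rho_K|_{G_M}\otimes\nu$ for a character $\nu$ of $G_M$. If $M=F$, we apply Ramakrishnan's transfer from $\mrm{GL}_2\times\mrm{GL}_2$ to $\mrm{GL}_4$ \cite{Ram00}.

If $M\ne F$, we take for $\sigma'$ the conjugate of $\sigma$ under $\mrm{Gal}(M/F)$. Since $A_5$ is perfect, $\rho_K|_{G_M}$ has no non-trivial self-twist. So $\nu$ is invariant under $\mrm{Gal}(M/F)$ and has two extensions to $G_F$. As $\rho_K|_{G_M}$ is irreducible, one of them satisfies
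\[
\otimes\mbox{-}\mrm{Ind}_M^F(\sigma)\cong\rho_K\otimes\nu.
\]
We then apply the Asai transfer \cite{Kri,Ram02}.

In both cases the transfer is compatible with the local Langlands correspondence at every place. After twisting by $\nu^{-1}$ we obtain an isobaric automorphic representation $\Pi$ of $\mrm{GL}_4(\A_F)$ with the local parameters of $\rho_K$. Its cuspidal summands are unitary, because their Satake parameters are roots of unity. The function $L^S(s,\Pi\times\tilde\Pi)=L^S(s,\rho_K\otimes\tilde\rho_K)$ has a simple pole at $s=1$, so $\Pi$ is cuspidal.
\end{proof}

\begin{remark}\label{indep}
Suppose $F$ is totally real and $K\otimes_FF_v\cong\bb{R}\times\bb{C}^2$ at every real place. Then $\sigma$ and $\sigma'$ are totally odd, and, as in \cite{For}, one can use \cite[Th\'eor\`eme 0.3]{PS} in place of Theorem \ref{C}. For these fields, Corollary \ref{quintic} and everything below are independent of Theorem \ref{artin}.
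\end{remark}

\section{Growth of the analytic rank}

Let $E$ be a modular elliptic curve of conductor $\mathfrak{N}$ over a totally real field $F$ of degree $d$. An \'etale quintic algebra $B$ over $F_v$ has a four-dimensional representation $\rho_B$, defined in the same way as $\rho_K$. We write $\varepsilon(E/F_v,\rho_B)=\pm1$ for the local root number of the twist, and put
\[
e_v(B)=\varepsilon(E/F_v,\rho_B)\cdot\det\rho_B(-1).
\]
Let $p_v$ be the probability measure on isomorphism classes of such algebras that is proportional to $|\mrm{disc}\,B|_v/\#\mrm{Aut}(B)$; the discriminant is omitted if $v$ is real. At a real place it gives mass $1/26$, $10/26$ and $15/26$ to $\bb{R}^5$, $\bb{R}^3\times\bb{C}$ and $\bb{R}\times\bb{C}^2$.

\begin{definition}\label{def:kappa}
We set $\kappa_v(E)=\sum_Bp_v(B)e_v(B)$ and $\kappa(E)=\prod_{v\mid\mathfrak{N}}\kappa_v(E)$.
\end{definition}

The root numbers needed below are known from the work of Rohrlich \cite{Roh} and V.~Dokchitser \cite{Dok}. For quadratic twists, a similar product of local averages appears in \cite{KMR}.

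\begin{lemma}\label{signs}
Let $v$ be a place of $F$.
\begin{enumerate}
\item[(i)] If $v$ is real, then $e_v(B)$ is the sign of the discriminant of $B$, and $\kappa_v(E)=3/13$.
\item[(ii)] If $v$ is finite and $E$ acquires good reduction over an abelian extension of $F_v$, then $e_v$ is identically $1$ and $\mrm{ord}_v\mathfrak{N}$ is even.
\item[(iii)] At every other finite place, $|\kappa_v(E)|<1$.
\item[(iv)] At a prime of multiplicative reduction, $\kappa_v(E)$ is given by \eqref{eq:mult}.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here $\rho_B$ is a sum of four characters, and each twist of $E$ has root number $-1$. Thus $e_v(B)=\det\rho_B(-1)$, whose mean is $(1-10+15)/26$.

(ii) The hypothesis says precisely that the local parameter of $E$ has the form $\chi\oplus\chi^{-1}$. Its conductor exponent is even, and
\[
\varepsilon(E/F_v,\rho_B)=\det(\chi\otimes\rho_B)(-1)=\det\rho_B(-1).
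\]

(iii) The local representation of $\mrm{PGL}_2(F_v)$ is now square integrable. By Waldspurger \cite{Wal} (see also \cite{DD}), there is a quadratic extension $L/F_v$ whose character $\eta$ satisfies $\varepsilon(E/F_v,\eta)\,\eta(-1)=-\varepsilon(E/F_v,\mathbf{1})$. Then $e_v(F_v^3\times L)=-1$, while $e_v(F_v^5)=1$.

(iv) Let $\chi$ be the unramified character with value $a_v$ at a uniformizer. By \cite[Theorem 2]{Roh}, $e_v(B)=(-1)^{\langle\chi,\rho_B\rangle}$. A field factor of $B$ of residue degree $f$ contributes one copy of $\chi$ to $\rho_B\oplus\mathbf{1}$ if $a_v^f=1$, and none otherwise. Therefore $e_v(B)=-a_v\prod(-a_v^f)$, the product being over the field factors of $B$.

By Serre's mass formula (see \cite{Bha07}), the sum of $|\mrm{disc}|_v/\#\mrm{Aut}$ over the fields with ramification index $e$ and residue degree $f$ is $q^{f(1-e)}/f$. The total mass of the quintic algebras is thus the coefficient of $x^5$ in
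\[
\exp\Big(\sum_{e,f\ge1}\frac{(q^{1-e}x^e)^f}f\Big)=\prod_{e\ge1}(1-q^{1-e}x^e)^{-1},
\]
which is $1+q^{-1}+2q^{-2}+2q^{-3}+q^{-4}$. In the same way, the mass weighted by $e_v$ is the coefficient of $x^5$ in $-a_v\prod_e(1-a_vq^{1-e}x^e)$, which is $q^{-4}-2a_vq^{-3}$.
\end{proof}

\begin{theorem}\label{parity}
Let $K/F$ be a quintic extension. Assume that $F=\bb{Q}$ or that the discriminant of $K/F$ is totally positive. Then $L(E/K,s)/L(E/F,s)$ is entire, and
\[
(-1)^{\ran(E/K)-\ran(E/F)}=\prod_{v\mid\mathfrak{N}\infty}e_v(K\otimes_FF_v).
\]
\end{theorem}

\begin{proof}
The ratio is $L(E,\rho_K,s)$. Let $\pi_E$ be the unitary cuspidal representation attached to $E$, and let $\Pi_i$ be the cuspidal representations that Corollary \ref{quintic} attaches to the constituents of $\rho_K$. The local Langlands correspondence preserves the factors of pairs \cite{HT}, so
\[
\Lambda(E,\rho_K,s)=\prod_i\Lambda\big(s-\tfrac12,\pi_E\times\Pi_i\big),
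\]
and the $\varepsilon$-factors agree as well. No $\Pi_i$ is a twist of $\pi_E$, because $\pi_E$ is square integrable at infinity. By Rankin--Selberg theory (see \cite{Cog}), the product is entire and satisfies a functional equation $s\mapsto2-s$ with sign $\prod_v\varepsilon(E/F_v,\rho_{K\otimes F_v})$. Since $\prod_v\det\rho_{K\otimes F_v}(-1)=1$, this sign is $\prod_ve_v(K\otimes_FF_v)$. The primes of good reduction contribute $1$ by Lemma \ref{signs}(ii).
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
The assertions about entireness are contained in Theorem \ref{parity}. For the densities we use \cite[Theorems 1 and 2]{BSW}. Given \'etale quintic algebras $B_v$ at finitely many places, the number of $S_5$-quintic extensions with $K\otimes_FF_v\cong B_v$ at these places, and with discriminant of norm at most $X$, is
\[
\Big(\prod_vp_v(B_v)+o(1)\Big)c_{5,F}X.
\]

Let $F=\bb{Q}$. The $S_5$-fields have density one among quintic fields \cite{Bha10}. So the sign in Theorem \ref{parity} has mean value $\kappa_\infty(E)\kappa(E)=\frac3{13}\kappa(E)$, and it equals $-1$ with density $\frac12-\frac3{26}\kappa(E)$. This proves Theorem \ref{A}.

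For general $F$, fix $B_v\in\{\bb{R}^5,\bb{R}\times\bb{C}^2\}$ at each real place. In this family the sign has mean value $\kappa(E)$, so it equals $-1$ with density $(1-\kappa(E))/2$. Together these families have density $(16/26)^d$, and the family of Remark \ref{indep} alone has density $(15/26)^d$. The criterion for $\kappa(E)<1$ is Lemma \ref{signs}(ii) and (iii). It is met if $j(E)$ is not integral or if $\mathfrak{N}$ is not a square, and the upper bound $G_5(E_{/F};X)\ll X$ follows from \cite{BSW}. This proves Theorem \ref{B}.
\end{proof}

\begin{example}\label{ex}
If $E_{/\bb{Q}}$ has a prime of multiplicative reduction, then \eqref{eq:mult} gives $|\kappa(E)|\le5/37$, so that $|\delta(E)-\frac12|\le\frac{15}{962}$. For $E=X_0(11)$ we find $\delta(E)=\frac12+\frac{63}{422162}$, and the analytic rank grows over more than half of all quintic fields.

At the other extreme, the curve $y^2+y=x^3+x^2-12x-17$ (compare \cite{DD}) has discriminant $37^3$ and $j$-invariant $2^{12}$. It acquires good reduction over $\bb{Q}_{37}(37^{1/4})$, which is abelian over $\bb{Q}_{37}$. Hence $\kappa(E)=1$ and $\delta(E)=5/13$. Its analytic rank grows by an odd number over a quintic field if and only if that field has exactly one complex place.
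\end{example}

\begin{thebibliography}{KMR13}

\bibitem[AC89]{AC} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, Princeton Univ. Press, 1989.

\bibitem[Bha04]{Bha04} M.~Bhargava, \emph{Higher composition laws I}, Ann. of Math. 159 (2004), 217--250.

\bibitem[Bha07]{Bha07} M.~Bhargava, \emph{Mass formulae for extensions of local fields, and conjectures on the density of number field discriminants}, Int. Math. Res. Not. (2007), rnm052.

\bibitem[Bha10]{Bha10} M.~Bhargava, \emph{The density of discriminants of quintic rings and fields}, Ann. of Math. 172 (2010), 1559--1591.

\bibitem[BSW15]{BSW} M.~Bhargava, A.~Shankar and X.~Wang, \emph{Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces}, arXiv:1512.03035.

\bibitem[Boo03]{Boo} A.~Booker, \emph{Poles of Artin $L$-functions and the strong Artin conjecture}, Ann. of Math. 158 (2003), 1089--1098.

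\bibitem[BK11]{BK} A.~Booker and M.~Krishnamurthy, \emph{A strengthening of the $\mrm{GL}(2)$ converse theorem}, Compos. Math. 147 (2011), 669--715.

\bibitem[BFH04]{BFH} D.~Bump, S.~Friedberg and J.~Hoffstein, \emph{Sums of twisted $\mrm{GL}(3)$ automorphic $L$-functions}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004, 131--162.

\bibitem[Cal13]{Cal} F.~Calegari, \emph{The Artin conjecture for some $S_5$-extensions}, Math. Ann. 356 (2013), 191--207.

\bibitem[Cog04]{Cog} J.~Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $\mrm{GL}_n$}, in Lectures on automorphic $L$-functions, Fields Inst. Monogr. 20, Amer. Math. Soc., 2004.

\bibitem[DD09]{DD} T.~Dokchitser and V.~Dokchitser, \emph{Elliptic curves with all quadratic twists of positive rank}, Acta Arith. 137 (2009), 193--197.

\bibitem[Dok05]{Dok} V.~Dokchitser, \emph{Root numbers of non-abelian twists of elliptic curves}, Proc. London Math. Soc. 91 (2005), 300--324.

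\bibitem[For18]{For} M.~Fornea, \emph{Growth of the analytic rank of modular elliptic curves over quintic extensions}, arXiv:1802.07290.

\bibitem[HT01]{HT} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, Princeton Univ. Press, 2001.

\bibitem[Hen12]{Hen} G.~Henniart, \emph{Induction automorphe globale pour les corps de nombres}, Bull. Soc. Math. France 140 (2012), 1--17.

\bibitem[JL70]{JL} H.~Jacquet and R.~P.~Langlands, \emph{Automorphic forms on $\mrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem[KMR13]{KMR} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. 178 (2013), 287--320.

\bibitem[Kri03]{Kri} M.~Krishnamurthy, \emph{The Asai transfer to $\mrm{GL}_4$ via the Langlands--Shahidi method}, Int. Math. Res. Not. (2003), 2221--2254.

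\bibitem[LOT21]{LOT} R.~J.~Lemke Oliver and F.~Thorne, \emph{Rank growth of elliptic curves in nonabelian extensions}, Int. Math. Res. Not. (2021), no.~24; arXiv:1810.04018.

\bibitem[Liu26]{Liu} B.~Liu, \emph{Two alternative proofs of Artin holomorphy and the extended Riemann hypothesis, with applications}, preprint, arXiv:2612.28560.

\bibitem[PS16]{PS} V.~Pilloni and B.~Stroh, \emph{Surconvergence, ramification et modularit\'e}, Ast\'erisque 382 (2016), 195--266.

\bibitem[Ram00]{Ram00} D.~Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mrm{SL}(2)$}, Ann. of Math. 152 (2000), 45--111.

\bibitem[Ram02]{Ram02} D.~Ramakrishnan, \emph{Modularity of solvable Artin representations of $\mrm{GO}(4)$-type}, Int. Math. Res. Not. (2002), 1--54.

\bibitem[Roh96]{Roh} D.~Rohrlich, \emph{Galois theory, elliptic curves, and root numbers}, Compos. Math. 100 (1996), 311--349.

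\bibitem[Ser77]{Ser} J.-P.~Serre, \emph{Modular forms of weight one and Galois representations}, in Algebraic number fields (Durham, 1975), Academic Press, 1977, 193--268.

\bibitem[Wal91]{Wal} J.-L.~Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. 3 (1991), 219--307.

\bibitem[Zag81]{Zag} D.~Zagier, \emph{Eisenstein series and the Riemann zeta function}, in Automorphic forms, representation theory and arithmetic (Bombay, 1979), Springer, 1981, 275--301.

\end{thebibliography}

\end{document}
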